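\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{claim}{Claim}[section]
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sig}{\mathrm{sig}}

\title{Near-optimal distance summation in planar graphs\\ and graphs of bounded Euler genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Wiener index (the sum of all pairwise distances) of a weighted, directed $n$-vertex graph of Euler genus at most $g$ can be computed in time
\[ \Ot_g(n^{3/2}). \]
This is new already for planar graphs, where the best previous bound was $\Ot(n^{5/3})$ [Gawrychowski, Kaplan, Mozes, Sharir, Weimann; SICOMP 2021]. We also give a matching reduction: time $\Oh(n^{3/2-\varepsilon})$ for undirected planar graphs would solve Exact Triangle on $K$ vertices in time $\Oh(K^{3-2\varepsilon})$. A variant of the reduction gives a superlinear barrier even for unweighted planar graphs.

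The main ingredient is a partition of the distance matrix into rectangles of total size $\Ot_g(n^{3/2})$, such that all shortest paths of one rectangle pass through a common vertex. This size is optimal up to logarithmic factors. Within the same time bound, the partition yields all eccentricities, all ball sizes, the stretch factor, and, when shortest paths are unique, all betweenness centralities.
\end{abstract}

\section{Introduction}

The two basic summaries of the metric of a graph $G$ are its \emph{diameter}, the largest distance, and its \emph{Wiener index} $\sum_{u,v}\dist(u,v)$, which determines the average distance. In a sparse graph both can be obtained in time $\Ot(n^2)$ by running Dijkstra's algorithm from every vertex.\footnote{Throughout, $n$ is the number of vertices. The notation $\Ot(\cdot)$ suppresses polylogarithmic factors, and a subscript lists parameters that are treated as constants.} Under the Strong Exponential Time Hypothesis, neither can be obtained polynomially faster~\cite{RV13}.

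On restricted classes, the two problems have long advanced together. Cabello and Knauer~\cite{CK09} solved both in near-linear time for constant treewidth. Cabello~\cite{Cab19} solved both in time $\Ot(n^{11/6})$ for planar graphs using Voronoi diagrams, and Gawrychowski, Kaplan, Mozes, Sharir, and Weimann~\cite{GKMSW21} brought this down to $\Ot(n^{5/3})$. Le and Wulff-Nilsen~\cite{LW24} gave subquadratic algorithms for both in unweighted $K_h$-minor-free graphs, with savings in the exponent that vanish as $h$ grows.

More recent progress concerns maxima. Kluk, Pilipczuk, Pilipczuk, and Stamoulis~\cite{KPPS25} compute all eccentricities of an unweighted, undirected graph of Euler genus $g$ in time $\Oh_g(n^{2-1/25})$, so the exponent need not depend on the surface. For planar graphs, the diameter can now be found in time $\Ot(n^{8/5})$ in the unweighted, undirected case~\cite{FMW26}, and, by a result of Zheng and Prigan~\cite{ZP26}, in time $\Ot(n^{3/2})$ in general. The latter algorithm rests on upper envelopes, which discard the very terms that a sum has to account for. To our knowledge, $\Ot(n^{5/3})$ has remained the best bound for the Wiener index of planar graphs, and no superlinear lower bound has been known for it.

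\paragraph{Graphs of bounded Euler genus.}
We give an algorithm and a reduction that meet at the exponent $3/2$, on the sphere and on every other fixed surface. Input graphs are directed and strongly connected, with nonnegative real weights; connected undirected graphs are a special case. Our algorithms are randomized and succeed with high probability.

\begin{theorem}\label{thm:wiener}
For every integer $g\geq 0$, the Wiener index of an $n$-vertex graph of Euler genus at most $g$ can be computed in time $\Ot_g(n^{3/2})$.
\end{theorem}

In \textsc{Exact Triangle}, we are given a $K$-vertex graph with integer edge weights, and we ask for a triangle of total weight zero. Both all-pairs shortest paths and 3SUM reduce to this problem~\cite{VW13,VW18}.

\begin{theorem}\label{thm:lower}
Let $0<\varepsilon\leq 1/3$.
\begin{enumerate}[label=(\roman*),nosep]
\item Suppose that the Wiener index of undirected planar graphs with polynomially bounded integer weights can be computed in time $\Oh(n^{3/2-\varepsilon})$. Then \textsc{Exact Triangle} with polynomially bounded weights can be solved in time $\Oh(K^{3-2\varepsilon})$.
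\item Suppose that the Wiener index of unweighted, undirected planar graphs can be computed in time $\Oh(n^{4/3-\varepsilon})$. Then the triangles of a $K$-vertex graph can be counted in time $\Oh(K^{3-3\varepsilon/2})$.
\end{enumerate}
\end{theorem}

Both reductions are combinatorial. Hence, among combinatorial algorithms, the exponent in Theorem~\ref{thm:wiener} is optimal unless Boolean matrices can be multiplied combinatorially in truly subcubic time~\cite{VW18}. Part (ii) is mainly of interest for such algorithms. Fine-grained lower bounds in planar graphs were known for dynamic distances~\cite{AD16} and for cut problems~\cite{ACK20}.

Theorem~\ref{thm:wiener} follows from a structural result. A \emph{rectangle} is a nonempty set of the form $U\times V$, and its \emph{size} is $|U|+|V|$. A vertex $s$ is a \emph{hub} of a rectangle $U\times V$ of pairs of vertices if
\[ \dist(u,v)=\dist(u,s)+\dist(s,v)\qquad\text{for all }(u,v)\in U\times V. \]
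A \emph{hub partition} of $G$ is a partition of all ordered pairs of distinct vertices into rectangles. Each rectangle is listed together with a hub $s$ and the distances $\dist(u,s)$ and $\dist(s,v)$. The size of the partition is the total size of its rectangles.

\begin{theorem}\label{thm:partition}
For every integer $g\geq 0$, a hub partition of size $\Ot_g(n^{3/2})$ of an $n$-vertex graph of Euler genus at most $g$ can be computed in time $\Ot_g(n^{3/2})$. There are undirected planar graphs in which every hub partition has size $\Omega(n^{3/2})$.
\end{theorem}

A \emph{cover} of this size follows at once from the separator theorem. However, a cover offers about $\sqrt n$ candidate hubs for each pair, and does not say which one is right.

Let us explain how we decide this. Consider sources $u$ and targets $v$ on the two sides of a separator with $b$ vertices, called sites. A source $u$ induces a Voronoi diagram on the targets. It is known that its cells split into $\Oh(b)$ intervals, such that on each interval membership in the cell of $c$ is decided by comparing $c$ with one rival site $p_u$~\cite{GKMSW21,ZP26}. The rival depends on $u$, and preparing the targets for all $b^2$ pairs of sites is what leads to the exponent $5/3$.

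Our new step is to also build the diagram that every \emph{target} induces on the sources. This gives a second rival $q_v$, which decides the same question. Distance profiles on a face cross only in restricted ways~\cite{LP19,ZP26}, and we show that they cannot cross both near $p_u$ and near $q_v$. Consequently, after a polylogarithmic amount of splitting, the targets can be sorted so that every source routes a prefix of them through $c$. Higher genus is handled with $\mathbb Z_2$-homology signatures, as used for instance in~\cite{EN11}.

\paragraph{Generalizations.}
A hub partition combines well with the range searching technique of~\cite{CK09}, so we can allow apices.

\begin{theorem}\label{thm:apices}
For all integers $g,k\geq 0$, given an $n$-vertex graph $G$ and a set $Z$ of at most $k$ vertices such that $G-Z$ has Euler genus at most $g$, a hub partition of $G$ can be computed in time $\Ot_{g,k}(n^{3/2})$.
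\end{theorem}

\begin{corollary}\label{cor:apps}
For graphs of Euler genus at most $g$, each of the following can be computed in time $\Ot_g(n^{3/2})$:
\begin{enumerate}[label=(\roman*),nosep]
\item the product of the distance matrix with a given vector, and all eccentricities;
\item given radii $r_u$, the numbers $|\{v\colon \dist(u,v)\leq r_u\}|$ for all $u$;
\item if the vertices are distinct points of the plane, the stretch factor $\max_{u\neq v}\dist(u,v)/\|u-v\|$;
\item if shortest paths are unique, the number of shortest paths through every vertex and arc.
\end{enumerate}
Items (i)--(iii) also hold in the setting of Theorem~\ref{thm:apices}.
\end{corollary}

Item (i) contains Theorem~\ref{thm:wiener}. As a by-product, it improves the exponent $2-1/25$ of~\cite{KPPS25} to $3/2$, with weights and directions allowed. Item (ii) improves the $\Ot(n^{15/8})$ bound of~\cite{Cab19} for counting the pairs within a given distance in a planar graph.

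\paragraph{Discussion.}
We leave two gaps. For unweighted graphs, our bounds place the exponent between $4/3$ and $3/2$. Moreover, we do not handle clique-sums or vortices, so we do not know whether Theorem~\ref{thm:partition} holds for all $K_h$-minor-free graphs. We also stress that Theorem~\ref{thm:lower} uses summation in an essential way, and gives no lower bound for the diameter.

\paragraph{Organization.}
Section~\ref{sec:patches} contains the main argument. In Section~\ref{sec:algo} we derive the upper bounds, and in Section~\ref{sec:lower} we prove the lower bounds.

\section{Preliminaries}

\paragraph{Basic graph notation.}
We write $[q]=\{1,\ldots,q\}$. Planarity and Euler genus refer to the underlying simple graph. A graph of Euler genus at most $g$ has $\Oh_g(n)$ edges, and can be embedded in time $\Oh_g(n)$~\cite{Moh99}. By adding arcs of very large weight, we assume that every edge carries arcs in both directions. We append to each weight a random positive integer of polynomial size and compare lexicographically. Then all weights are positive and, with high probability, all shortest paths are unique~\cite{MVV87}. We assume this from now on. A hub for the perturbed weights is also a hub for the original ones.

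\paragraph{Algorithmic tools.}
The first tool is multidimensional divide-and-conquer.

\begin{lemma}[\cite{Ben80}]\label{lem:dom}
Let $|U|+|V|=m$, and let $x\colon U\to\mathbb R^k$ and $y\colon V\to\mathbb R^k$. The set of pairs $(u,v)$ with $x_i(u)\leq y_i(v)$ for all $i\in[k]$ can be partitioned into rectangles in time $\Oh_k(m\log^k m)$. This also bounds their total size. Any of the inequalities may be replaced with a strict one.
\end{lemma}

The next statement combines the construction of Voronoi diagrams by Mozes and Prigan~\cite{MP26} (see also~\cite[Theorem~2]{ZP26}, and~\cite{BGMPW25} for undirected graphs) with the point location structure of~\cite{GMWW18}.

\begin{theorem}[\cite{MP26,GMWW18}]\label{thm:voronoi}
Let $H$ be a plane digraph with $N$ vertices, nonnegative weights, and metric $d$, and let $S$ be the set of the $b$ vertices of one face. After $\Ot(Nb)$ preprocessing time, the following is possible. Given $\omega\colon S\to\mathbb R$ with $\omega(t)<\omega(s)+d(s,t)$ for all distinct $s,t\in S$, we can build in time $\Ot(b)$ a structure that, for any vertex $y$, returns in time $\Ot(1)$ a vertex $s\in S$ minimizing $\omega(s)+d(s,y)$.
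\end{theorem}

Finally, we need two ways of cutting an embedded graph.

\begin{theorem}[\cite{Mil86}]\label{thm:miller}
In a plane triangulation with $N$ weighted vertices, one can find in linear time a simple cycle with $\Oh(\sqrt N)$ vertices such that at most $2/3$ of the weight lies strictly on either side.
\end{theorem}

\begin{theorem}[\cite{AH78,CM07}]\label{thm:noose}
Given an $N$-vertex graph embedded in a surface of Euler genus $g>0$, one can find in time $\Ot_g(N^{3/2})$ a noncontractible simple closed curve that meets the graph only in vertices, and in $\Oh_g(\sqrt N)$ of them.
\end{theorem}

\section{Shortest paths between two patches}\label{sec:patches}

A \emph{patch} of $G$ is a plane graph $H$ with three kinds of vertices:
\begin{itemize}[nosep]
\item the \emph{interior}, which is a subset $X$ of $V(G)$;
\item \emph{boundary vertices}, each of which is a copy of a vertex of $G-X$ (a vertex may have several copies);
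\item \emph{hole vertices}.
\end{itemize}
We require that the edges of $H$ incident with $X$ correspond one-to-one to the edges of $G$ incident with $X$. Every other edge joins a boundary vertex to a hole vertex, and every boundary vertex has such an edge. In expressions involving $\dist$, a copy stands for its original.

This section is devoted to the following lemma. Note that it assumes nothing about $G$ outside the two patches.

\begin{lemma}\label{lem:key}
Let $A$ and $B$ be patches of $G$ with disjoint interiors $X_A$ and $X_B$, each having at most $N$ vertices, $b$ boundary vertices, and $h$ hole vertices. Assume that no boundary vertex is a copy of a vertex of $X_A\cup X_B$, and that we know the distance from every boundary vertex of $A$ to every boundary vertex of $B$. Then in time $\Ot_h(Nb)$ we can partition $X_A\times X_B$ into rectangles, each having a hub on the boundary of $B$.
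\end{lemma}

\subsection{Sites and signatures}\label{sec:sites}

Fix a patch $H$ with interior $X$ and parameters $N,b,h$ as above. We turn it into a weighted plane digraph $\widehat H$.

For each boundary vertex, keep one edge to a hole vertex and subdivide it. The new vertex is called a \emph{site}, and it represents the same vertex of $G$. Replace each hole vertex with a cycle through its sites, padded with \emph{dummy} sites to length at least three. The face bounded by this cycle is a \emph{hole}. Add edges, keeping the graph simple, until all other faces are triangles.

Every edge of $\widehat H$ carries two arcs. An arc that comes from $G$ and enters a vertex of $X$ keeps its weight. The arc from a site to its boundary vertex has weight $0$. All other arcs have weight $\Lambda$, a number exceeding three times the total weight of $G$. Let $d$ be the metric of $\widehat H$. For each site $s$, we compute a shortest path tree $T_s$ rooted at $s$ and the distances $d(s,\cdot)$.

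For a \emph{source} $u\in V(G)\setminus X$, put $\omega_u(s)=\dist(u,s)$, with $\omega_u(s)=0$ for dummy sites. The \emph{owner} of a vertex $y$ of $\widehat H$ is the site $s$ minimizing $\omega_u(s)+d(s,y)$. The \emph{cell} of $s$ is the set of vertices it owns.

\begin{observation}\label{obs:owner}
Every vertex has a unique owner, and every site owns itself. For $v\in X$, the minimum equals $\dist(u,v)$, and the owner is the site through which the shortest $u$-$v$ path enters $X$ for the last time. The cell of $s$ is closed under taking ancestors in $T_s$.
\end{observation}
\begin{proof}
For sites and boundary vertices, every alternative uses an arc of weight $\Lambda$. For $v\in X$, a value $\omega_u(s)+d(s,v)$ below $\Lambda$ is the length of a $u$-$v$ walk in $G$ that last enters $X$ through $s$, and the shortest path is unique. Finally, a site that is at least as good as $s$ at some vertex is also at least as good at its descendants in $T_s$.
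\end{proof}

\paragraph{Signatures.}
Fix a point $o$ inside a triangle. From $o$, draw a curve into each hole, following a tree in the dual graph and avoiding the other holes, so that these curves meet only at $o$. Replace each curve with a bundle of parallel curves that fan out inside the hole, one to each of its sites. We call these curves \emph{spokes}. Their order around $o$ defines a cyclic order on all sites.

The \emph{signature} $\sig(W)\in\mathbb Z_2^h$ of a walk $W$ records, for each hole, the parity of the number of crossings of $W$ with its bundle. For a signature $\sigma$ and a site $s$, let $\sigma[s]$ be the coordinate of the hole of $s$. We write $\sig_s(y)$ for the signature of the path from $s$ to $y$ in $T_s$, and tabulate these values. Note that a cycle has signature zero if and only if all holes lie on the same side of it as $o$.

\begin{lemma}\label{lem:parity}
Let $W$ be a walk between sites $s,t$, and let $W'$ be a walk between sites $s',t'$ that is vertex-disjoint from $W$. Then $\{s,t\}$ and $\{s',t'\}$ interleave in the cyclic order if and only if
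\[ \sig(W)[s']+\sig(W)[t']+\sig(W')[s]+\sig(W')[t]=1. \]
\end{lemma}
\begin{proof}
Close each walk with the spokes of its ends. Two closed curves in the plane cross an even number of times. The left-hand side counts, modulo $2$, the crossings of each walk with the spokes of the other. The only remaining crossing can occur at $o$, and it occurs exactly when the pairs interleave.
\end{proof}

\subsection{Rivals}

We next split every cell into intervals, each governed by a single rival site. For one hole, this structure appears in~\cite{GKMSW21,ZP26}. We need it for several holes, and with signatures.

\begin{lemma}\label{lem:rivals}
In time $\Ot_h(Nb)$ we can preprocess $\widehat H$ and fix, for each site $c$, a linear order $<_c$ on the remaining vertices, so that the following holds. Given $\omega_u$, we can partition all the orders $<_c$ into intervals in total time $\Ot_h(b)$. Every interval of $<_c$ receives a label $(p,\alpha)$, where $p\neq c$ is a site and $\alpha\in\mathbb Z_2^h$, with this property:
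\begin{itemize}[nosep]
\item[$(\ast)$] If $v$ lies in the interval but not in the cell of $c$, and $y$ is the first vertex outside that cell on the $c$-$v$ path in $T_c$, then $p$ owns $y$ and $\sig_c(y)+\sig_p(y)=\alpha$.
\end{itemize}
\end{lemma}

We call $p$ the \emph{rival} of the interval. By $(\ast)$, for every $v$ in the interval,
\begin{equation}\label{eq:test}
c\text{ does not own }v\quad\Longleftrightarrow\quad \omega_u(p)+d(p,v)<\omega_u(c)+d(c,v).
\end{equation}

\begin{proof}
Apply Theorem~\ref{thm:voronoi} to each hole separately and take the best of the answers. After $\Ot_h(b)$ time, this lets us find the owner of any vertex in time $\Ot_h(1)$.

Fix a site $c$. Call the edges outside $T_c$ \emph{chords}. Their duals form a spanning tree $T^*$ on the faces. Walk around $T_c$, starting and ending in the hole at $c$. We record a \emph{dart} $x\to y$ whenever the walk starts descending a tree edge $xy$, or crosses a chord $xy$ next to $x$. The resulting sequence of darts is the \emph{tour}. The order $<_c$ lists the vertices according to the tree darts entering them. We preprocess $T_c$ and $T^*$ for level ancestor and lowest common ancestor queries. None of this depends on $u$.

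Call an edge or a dart \emph{inner} if both its ends are in the cell of $c$. A dart $x\to y$ is an \emph{exit} if $x$ is in the cell and $y$ is not. The label of an exit is
\[ \bigl(p,\ \sig_c(x)+\sig(xy)+\sig_p(y)\bigr),\qquad\text{where $p$ owns $y$.} \]
A dart whose tail is outside the cell lies below a unique exit of $T_c$, and inherits its label. An inner dart inherits the label of the next dart that is not inner. Such a dart exists, because the neighbors of $c$ on its hole are outside the cell. These labels clearly satisfy $(\ast)$.

\begin{claim}\label{cl:runs}
The darts with a given label are consecutive in the tour.
\end{claim}
\begin{proof}
It suffices to consider exits. Let $e_i=(x_i\to y_i)$, for $i=1,2,3$, be exits in this order, where $e_1$ and $e_3$ have label $(p,\alpha)$. Let $C$ be the cycle formed by $e_1$, $e_3$, the $x_1$-$x_3$ path in $T_c$, and the $y_1$-$y_3$ path in $T_p$. Its signature is zero, so one of its sides, say $\Delta$, contains neither $o$ nor a hole.

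If we contract the subtree of $T_c$ on the cell of $c$, the exits appear around the resulting vertex in the order of the tour. Hence $e_2$ and the hole at $c$ lie on different sides of $C$, so $e_2$ lies in $\Delta$. No site is in the interior of $\Delta$, so the tree path to $y_2$ from its owner meets $C$. All vertices of $C$ are owned by $c$ or $p$, so $p$ owns $y_2$.

The $x_2$-$x_1$ path in $T_c$ stays in $\Delta$ until it first meets $C$, and then follows $C$. The same is true of the $y_2$-$y_1$ path in $T_p$. So the cycle defined by $e_1$ and $e_2$ lies in the closure of $\Delta$ and has signature zero. Thus $e_2$ has label $(p,\alpha)$.
\end{proof}

Call a face \emph{full} if all its vertices are in the cell of $c$. No hole is full, and no edge of a hole is inner.

\begin{claim}\label{cl:full}
Let $Y$ be a set of faces that contains no hole. If all chords with exactly one side in $Y$ are inner, then all faces of $Y$ are full.
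\end{claim}
\begin{proof}
The edges with exactly one side in $Y$ form an even subgraph. This subgraph is the symmetric difference of the fundamental cycles of its chords, so all its vertices are in the cell of $c$. Suppose that a vertex $y$ outside the cell lies on a face of $Y$. The tree path from $y$ back to its owner avoids the cell, so all faces incident with this path are in $Y$. But the owner lies on a hole.
\end{proof}

\begin{claim}\label{cl:eval}
The label of any dart can be computed in time $\Ot_h(1)$.
\end{claim}
\begin{proof}
For a dart that is not inner, we find the relevant exit by binary search over the ancestors of its tail. So consider an inner dart. Right after it, the walk is in a triangle $f$ that has this dart as a side. If $f$ is not full, then the next dart leads to the third vertex of $f$, and is an exit.

Otherwise, let $F$ be the component containing $f$ of the subgraph of $T^*$ induced by the full faces. By Claim~\ref{cl:full}, each component of $T^*-F$ contains a hole. So at most $h$ chords leave $F$, and each of them enters the first non-full face on the $T^*$-path from $f$ to some hole.

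To find that face, cut the path at the at most $h$ faces where the paths from $f$ to the other holes branch off or end. If a segment starts with a full face, then by Claim~\ref{cl:full} its full faces form a prefix. Hence we can test the ends of the segments in order, and then run one binary search.

Now take the first later dart that belongs to a chord leaving $F$. This dart and all darts skipped on the way are inner. After it the walk is in a non-full triangle, and the first case applies.
\end{proof}

Contracting the cells yields a planar graph on $\Oh_h(b)$ vertices. So there are $\Oh_h(b)$ pairs of adjacent cells, and $\Oh_h(b)$ distinct labels in total over all sites $c$. By Claims~\ref{cl:runs} and~\ref{cl:eval}, the interval of each label is found by binary search in time $\Ot_h(1)$.
\end{proof}

\subsection{Two rivals give an order}

Fix a site $c$, and order the other sites linearly by cutting the cyclic order at $c$. We say that a source $u$ \emph{accepts} a vertex $v\in X$ if $c$ owns $v$ with respect to $\omega_u$, and that $u$ \emph{rejects} $v$ otherwise. The next lemma is the heart of the paper.

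\begin{lemma}\label{lem:order}
Let $U$ be a set of sources whose weights $\omega_u$ are known, and let $V\subseteq X$. Suppose that we are given sites $p_u\neq c$ for $u\in U$ and $q_v\neq c$ for $v\in V$, and signatures $\alpha,\beta$, such that:
\begin{enumerate}[label=(\alph*),nosep]
\item for each $u$, the set $V$ lies in one interval of Lemma~\ref{lem:rivals}, with label $(p_u,\alpha)$;
\item if $u$ rejects $v$, then $\omega_u(q_v)+d(q_v,v)<\omega_u(c)+d(c,v)$;
\item $\sig_c(v)+\sig_{q_v}(v)=\beta$ for all $v$, all $p_u$ lie on one hole, and all $q_v$ lie on one hole;
\item either $p_u\leq q_v$ for all $u,v$, or $p_u\geq q_v$ for all $u,v$.
\end{enumerate}
Then the accepted pairs of $U\times V$ can be partitioned into rectangles in time $\Ot_h(|U|+|V|)$.
\end{lemma}
\begin{proof}
By reversing the order if necessary, assume that $p_u\leq q_v$ for all $u,v$. For $v,v'\in V$, put
\[ \varphi_{v,v'}(z)=d(z,v)-d(z,v'). \]
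By the triangle inequality, $\varphi_{v,v'}$ does not increase along a shortest path towards $v$. By (c), the bit
\[ \chi=(\alpha+\beta)[c]+(\alpha+\beta)[q_v]+\beta[p_u]+\beta[q_{v'}] \]
does not depend on $u,v,v'$. Let $m(v,v')$ be $\min(q_v,q_{v'})$ if $\chi=0$, and $\max(q_v,q_{v'})$ if $\chi=1$.

\begin{claim}\label{cl:compare}
If some $u\in U$ accepts $v$ and rejects $v'$, then $\varphi_{v,v'}(m(v,v'))>\varphi_{v,v'}(c)$.
\end{claim}
\begin{proof}
Write $\varphi=\varphi_{v,v'}$, $p=p_u$, $q=q_v$, and $q'=q_{v'}$. Let $y$ be the first vertex outside the cell of $c$ on the $c$-$v'$ path in $T_c$. Let $W_1$ be the walk that follows $T_p$ from $p$ to $y$ and then $T_c$ from $y$ to $v'$. Let $W_2$ be the $q'$-$v'$ path in $T_{q'}$.

Take a vertex $z$ on $W_1$ or $W_2$, and let $s$ be the first vertex of that walk. By $(\ast)$ or by (b), respectively,
\[ \omega_u(s)+d(s,z)+d(z,v')<\omega_u(c)+d(c,v'). \]
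Since $u$ accepts $v$, we also have
\[ \omega_u(c)+d(c,v)\leq \omega_u(s)+d(s,z)+d(z,v). \]
Adding these inequalities gives $\varphi(z)>\varphi(c)$. So $W_1$ and $W_2$ together form a walk $\Pi$ between $p$ and $q'$ on which $\varphi>\varphi(c)$. Its signature is
\[ \sig_p(y)+\sig_c(y)+\sig_c(v')+\sig_{q'}(v')=\alpha+\beta. \]

In particular $\varphi(q')>\varphi(c)$. If also $\varphi(q)>\varphi(c)$, we are done. Otherwise, the $c$-$v$ path in $T_c$ and the $q$-$v$ path in $T_q$ form a walk $\Theta$ between $c$ and $q$ on which $\varphi\leq\varphi(c)$. This walk is disjoint from $\Pi$ and has signature $\beta$. By Lemma~\ref{lem:parity}, the pairs $\{c,q\}$ and $\{p,q'\}$ interleave if and only if $\chi=1$.

On the other hand, we have $p<q$, $p\leq q'$, and $q\neq q'$, so these pairs interleave if and only if $q<q'$. For either value of $\chi$ we conclude that $m(v,v')=q'$, which proves the claim.
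\end{proof}

Write $v\prec v'$ when the inequality of Claim~\ref{cl:compare} holds. This can be tested in constant time. Since $m$ is symmetric and $\varphi_{v',v}=-\varphi_{v,v'}$, we never have both $v\prec v'$ and $v'\prec v$.

Let $S(v)$ be the set of sources in $U$ accepting $v$. By the claim, $S(v)\not\subseteq S(v')$ implies $v\prec v'$. Therefore the sets $S(v)$ form a chain, and $\prec$ correctly compares any two vertices with different sets. Merge sort using $\prec$ thus lists $V$ so that the sets $S(v)$ are non-increasing. Now every $u$ accepts a prefix of the list, and we find this prefix by binary search using~\eqref{eq:test}. It remains to apply Lemma~\ref{lem:dom} with $k=1$.
\end{proof}

\subsection{Combining the two sides}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Apply the construction of Section~\ref{sec:sites} to $B$, and to $A$ in the graph obtained from $G$ by reversing all arcs. We keep the original directions in the notation: $d_A(u,a)$ is a distance from $u\in X_A$ to a site of $\widehat A$, and $d_B(c,v)$ is a distance from a site of $\widehat B$ to $v\in X_B$. A vertex $u\in X_A$ is a source for $\widehat B$, with weights $\omega_u(c)=\dist(u,c)$. Symmetrically, $v\in X_B$ is a source for $\widehat A$, with weights $\omega_v(a)=\dist(a,v)$.

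For each non-dummy site $c$ of $\widehat B$, run Dijkstra's algorithm in $\widehat A$ with initial values $\dist(a,c)$. By Observation~\ref{obs:owner}, for every $u\in X_A$ this gives $\omega_u(c)$ and the site $a(u,c)$ through which the shortest $u$-$c$ path first leaves $X_A$. In the same way we find $\omega_v(a)$ and the site $c(a,v)$ through which the shortest $a$-$v$ path last enters $X_B$. Then we apply Lemma~\ref{lem:rivals} in $\widehat B$ for all $u\in X_A$, and in $\widehat A$ for all $v\in X_B$. All this takes time $\Ot_h(Nb)$.

For non-dummy sites $a$ of $\widehat A$ and $c$ of $\widehat B$, let
\[ U_{a,c}=\{u\in X_A\colon a(u,c)=a\},\qquad V_{a,c}=\{v\in X_B\colon c(a,v)=c\}. \]
Suppose that the shortest $u$-$v$ path first leaves $X_A$ through $a$ and last enters $X_B$ through $c$. Then $a$ occurs no later than $c$, so $(u,v)\in U_{a,c}\times V_{a,c}$ by the uniqueness of shortest paths. Moreover, $c$ owns $v$ with respect to $\omega_u$, and these conditions determine $c$ and $a$. It therefore suffices to partition into rectangles, for each $(a,c)$, the pairs of $U_{a,c}\times V_{a,c}$ in which $u$ accepts $v$ at the site $c$. All these rectangles have hub $c$.

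Fix $(a,c)$. For $(u,v)\in U_{a,c}\times V_{a,c}$ we have
\[ \omega_u(c)+d_B(c,v)\;=\;d_A(u,a)+\dist(a,c)+d_B(c,v)\;=\;d_A(u,a)+\omega_v(a). \]
Call this value $\ell$, and note that $\ell<\Lambda$. If $u$ rejects $v$, then $\ell>\dist(u,v)$, so $a$ does not own $u$ with respect to $\omega_v$. Let $r$ be the rival of the interval of $<_a$ that contains $u$ in the partition computed for $v$. By~\eqref{eq:test} we get $d_A(u,r)+\omega_v(r)<\ell$. In particular, $r$ is not a dummy site. For $q=c(r,v)$ we obtain
\begin{equation}\label{eq:convert}
\omega_u(q)+d_B(q,v)\;\leq\; d_A(u,r)+\dist(r,q)+d_B(q,v)\;=\;d_A(u,r)+\omega_v(r)\;<\;\ell,
\end{equation}
and hence $q\neq c$.

A \emph{left item} is a vertex $u\in U_{a,c}$ together with one of its intervals $I$ of $<_c$. It carries the label $(p,\alpha)$ of $I$. A \emph{right item} is a vertex $v\in V_{a,c}$ together with one of its intervals $J$ of $<_a$. If the rival $r$ of $J$ is not a dummy and $q=c(r,v)\neq c$, then the item carries $q$ and $\beta=\sig_c(v)+\sig_q(v)$. Otherwise, we call it \emph{free}. Two items \emph{match} if $v\in I$ and $u\in J$. Every pair of $U_{a,c}\times V_{a,c}$ arises from exactly one matching pair of items.

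Matching is a conjunction of four comparisons. So Lemma~\ref{lem:dom} partitions the matching pairs with a free right item into rectangles. By~\eqref{eq:convert}, all these pairs are accepted, and we output the rectangles.

Group the left items by $\alpha$ and the hole of $p$, and the non-free right items by $\beta$ and the hole of $q$. There are $\Oh_h(1)$ groups. For each pair of groups, apply Lemma~\ref{lem:dom} once to the matching pairs with $p\leq q$, and once to those with $p>q$. The intervals of one vertex are disjoint, so no resulting rectangle contains two items of the same vertex. Each rectangle satisfies the assumptions of Lemma~\ref{lem:order}, where (b) is given by~\eqref{eq:convert}. We apply that lemma and output the result.

The time spent on $(a,c)$ is near-linear in the number of its items. An interval of $<_c$ computed for $u$ is used only for the pair $(a(u,c),c)$, and symmetrically for $v$. By Lemma~\ref{lem:rivals}, the total number of items is therefore $\Ot_h(Nb)$, and so is the running time.
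\end{proof}

\section{Bounded Euler genus graphs with apices: the upper bounds}\label{sec:algo}

It remains to decompose $G$ recursively into patches. Both steps are standard (compare~\cite{FR06,KMS13}), and we spell them out in our terminology.

\begin{lemma}\label{lem:start}
If $G$ has Euler genus at most $g$, then in time $\Ot_g(n^{3/2})$ we can find a patch with $\Oh_g(n)$ vertices, $\Oh_g(\sqrt n)$ boundary vertices, and $\Oh_g(1)$ hole vertices, whose interior misses only $\Oh_g(\sqrt n)$ vertices of $G$.
\end{lemma}
\begin{proof}
Start with $G$, with all vertices interior. While some component is embedded in a surface other than the sphere, cut it along a curve given by Theorem~\ref{thm:noose}. Cap each of the at most two new boundary circles with a new hole vertex, adjacent to all copies of vertices on that circle. Contract the edges joining it to copies of old hole vertices. The other copies become boundary vertices, and edges between boundary vertices are deleted. Each cut decreases the genus of a surface or splits it into two surfaces of positive genus, so there are at most $2g$ cuts.
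\end{proof}

\begin{lemma}\label{lem:split}
Let $P$ be a patch with $N$ vertices, $b$ boundary vertices, and $h$ hole vertices. In time $\Oh_h(N)$ we can find a set $C$ of $\Oh_h(\sqrt N)$ interior vertices and at most eight patches $P_i$ whose interiors partition the rest of the interior of $P$. Every boundary vertex of $P_i$ is a boundary vertex of $P$ or a vertex of $C$. The parameters $N_i,b_i,h_i$ of $P_i$ satisfy $h_i\leq\max(h,7)$ and
\begin{align*}
N_i&\leq \tfrac23N+\Oh_h(\sqrt N), & \textstyle\sum_i N_i&\leq N+\Oh_h(\sqrt N),\\
b_i&\leq \tfrac23b+\Oh_h(\sqrt N), & \textstyle\sum_i b_i&\leq b+\Oh_h(\sqrt N).
\end{align*}
\end{lemma}
\begin{proof}
Triangulate $P$ with temporary edges and take a cycle given by Theorem~\ref{thm:miller}. Each side, together with the vertices of the cycle, gives a patch as follows. Remove the temporary edges. On the other side of the cycle, place a new hole vertex adjacent to all vertices of the cycle, and contract its edges to old hole vertices. Declare the remaining vertices of the cycle boundary vertices, and delete the edges between boundary vertices.

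We perform three rounds of such splits, giving unit weight first to all vertices, then to boundary vertices, and then to hole vertices. The bounds follow, with $h_i\leq\frac23(h+2)+1\leq\max(h,7)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:partition}]
Take the patch of Lemma~\ref{lem:start}, and run Dijkstra's algorithm in $G$ to and from every vertex $s$ outside its interior. All pairs involving such a vertex can then be listed in rectangles of the form $\{s\}\times V$ and $U\times\{s\}$, with hub $s$. This takes time $\Ot_g(n^{3/2})$.

We now describe a recursive procedure. It receives a patch $P$ and all distances between its boundary vertices, and partitions the pairs of distinct interior vertices of $P$. Apply Lemma~\ref{lem:split}. If $N$ is below a suitable constant depending on $g$, we instead take the whole interior as $C$ and create no smaller patches.

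Let $G_P$ consist of the arcs of $G$ incident with the interior of $P$, together with a \emph{shortcut} of weight $\dist(x,y)$ for every two vertices $x,y$ that have copies on the boundary of $P$. Distances in $G_P$ agree with those in $G$. Run Dijkstra's algorithm in $G_P$ to and from every boundary vertex and every vertex of $C$. We then treat the pairs as follows:
\begin{itemize}[nosep]
\item pairs involving a vertex of $C$ are listed directly, as above;
\item pairs from the interiors of two different patches $P_i,P_j$ are handled by Lemma~\ref{lem:key};
\item pairs from the interior of one patch $P_i$ are handled recursively.
\end{itemize}
The runs of Dijkstra's algorithm provide all the distances needed for this, and all the distances to be listed with the rectangles.

The number of hole vertices is $\Oh_g(1)$ throughout. So one call, without its recursive calls, takes time
\[ \Ot_g\bigl((b+\sqrt N)(N+b^2)\bigr)=\Ot_g(N^{3/2}+b^3). \]
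For $N$ above the chosen constant, Lemma~\ref{lem:split} gives
\[ \textstyle\sum_i N_i^{3/2}\leq 0.9\,N^{3/2}\qquad\text{and}\qquad \sum_i b_i^3\leq \tfrac12 b^3+\Oh_g(N^{3/2}). \]
By the first inequality, the sum of $N^{3/2}$ over all calls is $\Oh_g(n^{3/2})$. By the second, and since initially $b=\Oh_g(\sqrt n)$, so is the sum of $b^3$. The running time also bounds the size of the output.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apices}]
Make $G-Z$ strongly connected by adding arcs of very large weight, without increasing its genus, and compute a hub partition of it. Run Dijkstra's algorithm in $G$ to and from each $z\in Z$, and list the pairs involving $Z$ directly.

Consider a rectangle $U\times V$ of the partition. On it, $\dist(u,v)$ is the minimum of at most $k+1$ expressions of the form $x_i(u)+y_i(v)$: one for the hub and one for each apex. Break ties by the index $i$. For a fixed $i$, the pairs whose minimum is attained at $i$ are described by at most $k$ comparisons between $x_i(u)-x_j(u)$ and $y_j(v)-y_i(v)$. Lemma~\ref{lem:dom} partitions them into rectangles, whose hub is the vertex corresponding to $i$.
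\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps} and Theorem~\ref{thm:wiener}]
We process each rectangle $U\times V$ in time near-linear in its size. Let $s$ be its hub, and put $x_u=\dist(u,s)$ and $y_v=\dist(s,v)$.

For (i), given a vector $\xi$, the contribution of the rectangle to row $u$ is $x_u\sum_{v\in V}\xi_v+\sum_{v\in V}y_v\xi_v$. Its contribution to the eccentricity of $u$ is $x_u+\max_{v\in V}y_v$. Taking the all-ones vector and summing the rows gives the Wiener index. For (ii), sort the values $y_v$ and search for each $r_u-x_u$.

For (iii), the stretch of the rectangle is at most $\kappa$ if and only if $\min_{v\in V}(\|u-v\|-y_v/\kappa)\geq x_u/\kappa$ for all $u\in U$. This is decided by an additively weighted Voronoi diagram in the plane~\cite{For87}. Chan's technique~\cite{Cha99} turns the decision procedure into an optimization procedure with the same expected running time.

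For (iv), consider the call that produced the rectangle. We computed there a shortest path tree into $s$ and one out of $s$. Put demand $|V|$ on each $u\in U$ in the first tree, and demand $|U|$ on each $v\in V$ in the second. Process the calls bottom-up, computing the load of every tree arc by summing demands over subtrees. The load of a shortcut from $x$ to $y$ is passed to the parent call, as a demand on $y$ in the tree out of $x$; for the root call we use the trees computed in $G$. At the end, the load of each arc of $G$ is the number of shortest paths using it. The count for a vertex is obtained from the loads of the arcs entering it.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section all graphs are undirected. We use a variant of the grids of~\cite{GPPR04,AD16}. Such a grid stores a matrix in its distances, but only on top of a large term forced by planarity. We place two grids on opposite sides of the sphere, so that this term cancels when the two routes are compared.

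\begin{lemma}\label{lem:grid}
Let $W\geq1$ be an integer, and let $M$ be a $K\times K$ integer matrix with entries in $[-W,W]$. There is a plane graph $\Gamma(M)$ with $\Oh(K^2)$ vertices, positive integer weights of total $\Oh(WK^3)$, and vertices $\ell_1,\ldots,\ell_K,r_1,\ldots,r_K$ in this order on the outer face, such that
\[ \dist(\ell_i,r_j)=\Phi_{ij}+M_{ij},\qquad\text{where }\ \Phi_{ij}=4Wij+4WK(K-i)\leq 8WK^2. \]
\end{lemma}
\begin{proof}
Take the grid on $[K]\times\{0,\ldots,K\}$, with $\ell_i=(i,0)$ and $r_j=(K,j)$. Put $\lambda=4WK$ and $\rho_p(q)=4Wpq+M_{pq}$, where $M_{p0}=0$. Edges between consecutive rows have weight $\lambda$. The edge from $(p,q-1)$ to $(p,q)$ has weight $\rho_p(q)-\rho_p(q-1)$. This weight lies in $[4Wp-2W,4Wp+2W]$, so it is positive and non-decreasing in $p$.

The path along row $i$ and then down column $j$ has length $\Phi_{ij}+M_{ij}$. To see that it is shortest, consider the potential
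\[ \psi(p,q)=\rho_{\min(p,i)}(q)+\lambda|p-i|. \]
Along any edge, $\psi$ changes by at most the weight of that edge. For edges within a row, this follows from the monotonicity of the weights. For edges between rows, it follows from $0\leq\rho_{p+1}(q)-\rho_p(q)\leq2\lambda$. Finally, $\psi(\ell_i)=0$ and $\psi(r_j)=\Phi_{ij}+M_{ij}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:partition}]
Take $\Gamma(0)$ with $W=1$, and attach $K$ leaves to each $\ell_i$ and each $r_j$. The graph has $n=\Theta(K^2)$ vertices. Consider the $K^4$ pairs consisting of a leaf at some $\ell_i$ and a leaf at some $r_j$. For $i\neq i'$ and $j\neq j'$ we have $\Phi_{ij}+\Phi_{i'j'}\neq\Phi_{ij'}+\Phi_{i'j}$. So the pairs of this kind in a rectangle with a hub involve only one $i$ or only one $j$. Their number is thus at most $K$ times the size of the rectangle, and the total size is at least $K^3$.
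\end{proof}

\begin{lemma}\label{lem:count}
Let $M$ be as in Lemma~\ref{lem:grid}, and let $X_1,\ldots,X_K,Y_1,\ldots,Y_K$ be sets of integers from $[-R,R]$ of total size $m$. The number of tuples $(i,j,x,y)$ with $x\in X_i$, $y\in Y_j$, and $x+y+M_{ij}=0$ can be computed from the Wiener indices of twelve planar graphs. These graphs have $\Oh(K^2+m)$ vertices and positive integer weights of total $\Oh(WK^3+RK+m)$. Alternatively, they can be taken unweighted, with $\Oh(WK^3+RK+m)$ vertices.
\end{lemma}
\begin{proof}
Draw $\Gamma(M)$ in the upper hemisphere, and draw $\Gamma(-M)$ as its mirror image in the lower one. Let $L=R+4WK^2$. Join the two copies of each $\ell_i$, and of each $r_j$, by a \emph{connector}: a path of length $2L$ crossing the equator. The resulting graph is planar. For $x\in X_i$, place a vertex $u_{i,x}$ on the connector of $\ell_i$, at distance $L+x$ along it from the upper end. Define $v_{j,y}$ for $y\in Y_j$ on the connector of $r_j$ in the same way.

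A path from $u_{i,x}$ to $v_{j,y}$ that traverses a whole further connector has length at least $4L-2R\geq 2L+\Phi_{ij}$. Every other path uses only one of the grids. The best such paths have lengths $2L+\Phi_{ij}\pm(x+y+M_{ij})$. Hence
\[ \dist(u_{i,x},v_{j,y})=2L+\Phi_{ij}-|x+y+M_{ij}|. \]

Form four graphs by attaching leaves, with edges of unit weight, to all vertices $u_{i,x}$, to all vertices $v_{j,y}$, to both kinds, or to neither. By inclusion--exclusion, their Wiener indices determine the sum of the distances between the two kinds of leaves. This remains true if all edges are subdivided into unit edges. Thus we obtain
\[ \Sigma(M)=\sum_{i,j}\ \sum_{x\in X_i}\ \sum_{y\in Y_j}|x+y+M_{ij}|. \]
Repeat the construction, with $W+1$ in place of $W$, after adding $1$ and $-1$ to all entries of $M$. For an integer $z$, the value $|z+1|+|z-1|-2|z|$ is $2$ if $z=0$, and is $0$ otherwise. So the desired number is $\frac12\bigl(\Sigma(M+1)+\Sigma(M-1)\bigr)-\Sigma(M)$.
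\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For (i), let the vertex set be $[K]$. Give all non-edges and diagonal pairs a weight so large that they lie in no triple of weight zero, and let $W$ bound the absolute values of all weights $w_{ij}$. Put
\[ M_{ij}=w_{ij},\qquad X_i=\{4Wk+w_{ik}\colon k\in[K]\},\qquad Y_j=\{-4Wk+w_{kj}\colon k\in[K]\}. \]
An equation $x+y+M_{ij}=0$ forces $x$ and $y$ to come from the same $k$, so the solutions are exactly the ordered triangles of weight zero. Lemma~\ref{lem:count} counts them using graphs with $\Oh(K^2)$ vertices. The total time is $\Oh(K^{3-2\varepsilon})$.

For (ii), we may assume that the vertex set is $[K]$ with $K=t^2$. Split it into $t$ blocks of size $t$. For each ordered pair of blocks, let $i$ range over the first block and $j$ over the second. Put $M_{ij}=0$ if $ij$ is an edge, and $M_{ij}=1$ otherwise. Let
\[ X_i=\{2k\colon ik\text{ is an edge}\},\qquad Y_j=\{-2k\colon kj\text{ is an edge}\}. \]
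The solutions are exactly the triangles $ijk$. The matrix has order $t$, and we have $W=1$, $R=2t^2$, and $m\leq2t^3$. So Lemma~\ref{lem:count} uses unweighted graphs with $\Oh(t^3)$ vertices. Over all $t^2$ pairs of blocks, the time is $\Oh(t^2\cdot t^{4-3\varepsilon})=\Oh(K^{3-3\varepsilon/2})$.
\end{proof}

\end{document}
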